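\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[The arithmetic transition on strips]{The sharp arithmetic transition and the exact dimension of spectral measures for quasiperiodic operators on strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

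\begin{abstract}
We locate the arithmetic spectral transition for one-frequency quasiperiodic operators on strips of any width, with hopping of any finite range. For every irrational frequency $\alpha$ and a prevalent set of $C^r$ potentials, it occurs where the smallest nonnegative Lyapunov exponent $\gamma(E)$ equals the arithmetic exponent $\beta(\alpha)$. Where $\gamma>\beta$, the spectrum is pure point and eigenfunctions decay at the exact rate $\gamma-\beta$. Where $0<\gamma<\beta$, it is singular continuous, with local packing dimension exactly $1-\gamma/\beta$. No largeness of the potential is assumed. The main tool is a sharp lower bound on the tunneling amplitude across one almost period, valid at spectrally almost every energy.
\end{abstract}
\maketitle

\section{Introduction}

A positive Lyapunov exponent $L$ makes tunneling over a distance $q$ as small as $e^{-Lq}$, while a good rational approximation $p/q$ of the frequency makes sites at distance $q$ almost indistinguishable. In the hyperbolic regime, the spectral type of a quasiperiodic operator is decided by the competition between these effects. The second one is measured by
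\[
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}\in[0,\infty],
\]
where $p_n/q_n$ are the convergents of the frequency $\alpha$.

For Schr\"odinger operators on $\ell^2(\Z)$ with Lipschitz potentials, the sharp form of Gordon's argument excludes eigenvalues where $L(E)<\beta$ \cite{go,ayz,liu}. Point spectrum where $L(E)>\beta$ is known, for almost every phase, for the almost Mathieu operator \cite{ayz,jl}, for type I operators \cite{gj1}, and for monotone potentials \cite{jk,jls}. This transition is expected to be universal \cite{jl,jlt}.

Below the transition, Jitomirskaya and Zhang \cite{jz} bounded the packing dimension of spectral measures from below by $1-CL/\beta$. Jitomirskaya, Liu and Tcheremchantsev \cite{jlt} showed that this dimension detects the transition: for the almost Mathieu operator it is at most $2(1-L/\beta)$. They suggested that the factor $2$ may not be sharp. Levi \cite{levi} extended their bound to monotone potentials.

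All these results concern $2\times2$ transfer matrices. A second chain, or hopping to a second neighbor, produces several Lyapunov exponents, and it is then not even clear which quantity should be compared with $\beta$. We answer this question for the operators
\begin{equation}\label{H}
(Hu)(m)=\sum_{|k|\le R}T_k\,u(m+k)+\diag\big(v(\theta+m\alpha)\big)u(m)
\end{equation}
on $\ell^2(\Z,\C^w)$. Here $v:\T=\R/\Z\to\R^w$, and the $T_k$ are real $w\times w$ matrices with $T_{-k}=T_k^{t}$ and $\det T_R\ne0$. We assume that the nonzero off-diagonal matrix elements of $H$ make $\Z\times\{1,\dots,w\}$ a connected graph. The basic examples are the Laplacian on a strip of width $w$ and a chain with hopping of range $R$.

The transfer matrices of \eqref{H} are symplectic of size $2d$, where $d=Rw$. Let $L_1(E)\ge\dots\ge L_d(E)\ge0$ be their nonnegative Lyapunov exponents, and set
\[
\gamma(E)=L_d(E),\qquad L(E)=L_1(E)+\dots+L_d(E).
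\]
For analytic potentials, localization on strips and for long-range operators has been proved in various settings with Diophantine or almost every frequency \cite{bj,kl,hs,lwyz}. For singularity of spectral measures where $\gamma>0$, see \cite{wzz}. We are not aware of a sharp arithmetic transition for $d\ge2$, apart from models that reduce to $2\times2$ cocycles.

Our results hold for typical potentials, in the following sense. Fix an integer $r\ge2$, numbers $\nu>r$ and $\rho>0$, and any $v^0\in C^r(\T,\R^w)$. Let $\psi_0\in C_c^\infty(-2,2)$ satisfy $0\le\psi_0\le1$ and $\psi_0=1$ on $[-1,1]$, and let $\psi_1(y)=y\psi_0(y)$. Put
\begin{equation}\label{v}
v_a(y)=v_a^0(y)+\rho\sum_{j\ge2}2^{-\nu j}\sum_{k=0}^{2^j-1}\sum_{i=0,1}\xi_{j,k}^{a,i}\,\psi_i(2^jy-k),\qquad 1\le a\le w,
\end{equation}
where each term is extended periodically, and the coefficients $\xi$ are independent and uniform on $[-1,1]$. The series converges in $C^r$ and is as small as we wish if $\rho$ is small. Such expansions were introduced by Chulaevsky \cite{chu} to prove localization at strong disorder.

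\begin{theorem}\label{T1}
Let $\alpha\in\R\setminus\mathbb Q$ and $\theta\in\T$. For almost every $\xi$, the operator \eqref{H} with potential \eqref{v} has the following properties.
\begin{description}
\item[Case 1] The spectrum in $\{E:\gamma(E)>\beta\}$ is pure point, and every eigenfunction with energy in this set satisfies
\[
\limsup_{|m|\to\infty}\frac{\ln\|u(m)\|}{|m|}=-(\gamma(E)-\beta).
\]
\item[Case 2] There are no eigenvalues in $\{E:\gamma(E)<\beta\}$, and the spectrum in $\{E:0<\gamma(E)<\beta\}$ is purely singular continuous.
\end{description}
\end{theorem}

For a finite Borel measure $\mu$, let $\underline d_\mu(E)$ and $\overline d_\mu(E)$ be the lower and upper limits of $\ln\mu([E-\delta,E+\delta])/\ln\delta$ as $\delta\to0+$. Their essential suprema are the upper Hausdorff and upper packing dimensions of $\mu$. Let $\mu_\varphi$ be the spectral measure of a vector $\varphi$.

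\begin{theorem}\label{T2}
Let $\alpha\in\R\setminus\mathbb Q$ and $\theta\in\T$. For almost every $\xi$, every $\varphi\in\ell^2(\Z,\C^w)$, and $\mu_\varphi$-almost every $E$ with $\gamma(E)>0$,
\[
\underline d_{\mu_\varphi}(E)=0,\qquad
\overline d_{\mu_\varphi}(E)=\max\Big\{0,\,1-\frac{\gamma(E)}{\beta(\alpha)}\Big\}.
\]
The last expression means $0$ if $\beta=0$, and $1$ if $\beta=\infty$.
\end{theorem}

\begin{remark}\label{rem}
\begin{itemize}
\item By Fubini's theorem, for almost every $\xi$ the conclusions hold for almost every $\theta$. Since $v^0$ is arbitrary, they hold for a prevalent set of potentials in $C^r(\T,\R^w)$, in the sense of \cite{hsy}.
\item For $d\ge2$ some potentials must be excluded even in Case 2. Take three chains joined in a row by rungs of strength $t\neq0$. Let $v_1=v_3=2\lambda\cos2\pi y$ with $\ln\lambda>\beta>0$, and let $v_2\equiv E_0$, an eigenvalue of this almost Mathieu operator at the phase $\theta$. Vectors $(u,0,-u)$ show that $E_0$ is an eigenvalue of $H$. But $\gamma(E_0)\to0$ as $t\to0$, by continuity of the Lyapunov exponents of analytic cocycles \cite{ajs}.
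\item We do not determine the spectral type where $\gamma=\beta$. Our proof uses perturbations supported on short arcs, so it does not apply to a prescribed potential such as the cosine, or to typical analytic potentials.
\end{itemize}
\end{remark}

The starting point is a deterministic form of Gordon's lemma. Let $M_n$ be the transfer matrix at energy $E$ across the $q_n$ sites centered at the origin.

\begin{theorem}\label{T3}
Let $v$ be any Lipschitz potential and $\theta$ any phase. If $E$ is an eigenvalue of \eqref{H}, then
\[
\max_{0\le k\le d}|\tr\Lambda^kM_n|\le q_{n+1}^{-1}\,e^{(L(E)+o(1))q_n}.
\]
In particular, there are no eigenvalues in $\{E:L(E)<\beta\}$.
\end{theorem}

The last assertion uses only $\tr\Lambda^0M_n=1$, and it is sharp for $d=1$. To replace the sum $L$ by its smallest term $\gamma$, we show that $\tr\Lambda^{d-1}M_n$ has the largest possible size, $e^{(L-\gamma+o(1))q_n}$. After normalization, this trace is the tunneling amplitude across one almost period. It can vanish through interference between channels. Moreover, it has to be estimated exactly at the energies where $\tr\Lambda^dM_n$ is abnormally small, and an estimate at fixed energy discards those.

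We resolve this by estimating a resultant of two such polynomials, taken with respect to the potential at one site. The resultant does not depend on the potential at that site. Spectral averaging at that site therefore turns a fixed-energy bound into a bound at spectrally almost every energy.

The same coefficients define a scalar recurrence along multiples of $q_n$. An almost conserved quadratic form for this recurrence gives the lower bound in Theorem \ref{T2}. For the upper bound we follow the idea of partial localization from \cite{jlt}, but conclude with a covering argument in place of Borel transforms.

Finally, both sides of the transition do occur. Let $\gamma_\lambda$ and $\mathcal N_\lambda$ be the smallest exponent and the normalized density of states measure for the potential $\lambda v$, which is again of the form \eqref{v}.

\begin{prop}\label{large}
Let $R=1$. For almost every $\xi$ there is $C$, independent of $\alpha$, such that for all $\lambda_0\ge1$,
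\[
\frac1{\lambda_0}\int_{\lambda_0}^{2\lambda_0}\!\!\int|\gamma_\lambda(E)-\ln\lambda|\,d\mathcal N_\lambda(E)\,d\lambda\le C.
\]
\end{prop}

Thus, for most couplings, most states are singular continuous when $1\ll\lambda\ll e^\beta$ and localized when $\lambda\gg e^\beta$.

\section{Preliminaries}

The symbol $o(\cdot)$ refers to large scales, with $v$, $E$, any chosen solution and any small parameters fixed. It is uniform in lattice positions.

\subsection{Transfer matrices and Lyapunov exponents}
Let $T$ be the hopping part of \eqref{H}. For a sequence $u$ put
\[
U(m)=(u(m+R-1),\dots,u(m-R))\in\C^{2d}.
\]
For $x\in\C^w$, the equation $(Tu)(m)+\diag(x)u(m)=0$ takes the form $U(m+1)=A(x)U(m)$. By Green's formula, $A(x)$ preserves the form
\[
\Omega(U(0),\tilde U(0))=\sum_{i<0\le j\le i+R}\big(u(i)^tT_{j-i}\tilde u(j)-\tilde u(i)^tT_{j-i}u(j)\big),
\]
which is nondegenerate since $\det T_R\ne0$. Define $f_a$ by $\Omega(f_a,U(0))=u_a(0)$. Its only nonzero block is $u(-R)=T_{-R}^{-1}e_a$, and
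\begin{equation}\label{transv}
A(x)=A(0)\prod_{a=1}^w(I+x_aJ_a),\qquad J_a=\Omega(f_a,\cdot)f_a,\qquad J_aJ_b=0.
\end{equation}
Each $J_a$ has rank one. Hence every exterior power of a product of such matrices is affine in each scalar value of the potential.

We use a norm in which some real symplectic basis is orthonormal, and write $|B|_k=\|\Lambda^kB\|$. Every $B\in\Sp(2d,\R)$ has the form
\begin{equation}\label{KAK}
B=O_1\Big(\bigoplus_{j=1}^d\diag(s_j,s_j^{-1})\Big)O_2,\qquad s_1\ge\dots\ge s_d\ge1,
\end{equation}
with $O_1,O_2$ orthogonal and symplectic. So $|B|_k=|B|_{2d-k}=s_1\cdots s_k\ge1$ for $k\le d$.

Put $x_m=v(\theta+m\alpha)-E$, with $E$ subtracted from each component, and $A_{[m_1,m_2)}=A(x_{m_2-1})\cdots A(x_{m_1})$. Let
\[
L^k=\lim_{N\to\infty}\frac1N\int_\T\ln|A_{[0,N)}|_k\,d\theta .
\]
Then $L^d=L$, $L^{d\pm1}=L-\gamma$, and $L^{d\pm j}\le L-j\gamma$.

\begin{lemma}\label{upper}
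For every $\eps>0$ there are $C,\delta>0$ such that
\[
|A(z_{N-1})\cdots A(z_0)|_k\le Ce^{(L^k+\eps)N}
\]
for all $\theta,N,k$ and all $z_m\in\C^w$ with $|z_m-x_m|\le\delta$.
\end{lemma}

\begin{proof}
This is standard, cf. \cite{fu}. Choose $N_0$ with $\int\ln|A_{[0,N_0)}|_k\,d\theta<(L^k+\eps/2)N_0$ and cut the product into blocks of length $N_0$. Then use continuity and unique ergodicity of the rotation by $N_0\alpha$.
\end{proof}

The next inequality takes the place of Green function estimates. A related one for $d=1$ is \cite[Lemma 3.1]{gj2}.

\begin{lemma}\label{three}
Let $u$ be a real solution of $Hu=Eu$, let $m_1\le m\le m_2$, and put $N=m_2-m_1$. Then
\[
|A_{[m_1,m_2)}|_d\|U(m)\|\le e^{LN+o(N)}\big(e^{-\gamma(m-m_1)}\|U(m_1)\|+e^{-\gamma(m_2-m)}\|U(m_2)\|\big).
\]
\end{lemma}

\begin{proof}
Let $B=A_{[m,m_2)}$, $B'=A_{[m_1,m)}$ and $U=U(m)$. Choose unit $d$-vectors $X_0,Y_0$ such that $X=\Lambda^dB^*X_0$ and $Y=\Lambda^dB'Y_0$ satisfy $\langle X,Y\rangle=|BB'|_d$. With $\iota$ denoting contraction,
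\[
\|U\|^2\langle X,Y\rangle=\langle U\wedge X,U\wedge Y\rangle+\langle\iota_UX,\iota_UY\rangle .
\]
Here $U\wedge Y=\Lambda^{d+1}B'(U(m_1)\wedge Y_0)$ and $\iota_UX=\Lambda^{d-1}B^*\iota_{U(m_2)}X_0$. Therefore
\[
|BB'|_d\|U\|\le|B|_d|B'|_{d+1}\|U(m_1)\|+|B|_{d-1}|B'|_d\|U(m_2)\|,
\]
and Lemma \ref{upper} applies.
\end{proof}

Connectedness enters only through the following version of a theorem of Goldsheid and Margulis \cite{gm}.

\begin{lemma}\label{zar}
There is $K$ such that the products $\Pi(z)=A(z_{K-1})\cdots A(z_0)$, $z\in\R^{Kw}$, are Zariski dense in $\Sp(2d,\C)$.
\end{lemma}

\begin{proof}
Let $A_0=A(0)$, and let $Y_K$ be the Zariski closure of the set of all $A_0^{-K}\Pi(z)$. The $Y_K$ are irreducible and increasing, so they equal some $Y$ for large $K$. Also $(A_0^{-K}Y_{K'}A_0^K)Y_K\subset Y_{K+K'}$. This gives $A_0^{-1}YA_0\subset Y$, with equality by dimension, and then $YY\subset Y$. So $Y$ is an algebraic group normalized by $A_0$.

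Write $f\cdot g=\Omega(f,\cdot)g+\Omega(g,\cdot)f$. Such elements span $\mathfrak{sp}(2d,\C)$. For a site $s=(m,a)$ put $f_s=A_0^{-m}f_a$. By \eqref{transv}, the Lie algebra $\mathfrak y$ of $Y$ contains every $f_s\cdot f_s$. The $f_s$ span $\C^{2d}$, because $\Omega(f_{(m,a)},U(0))=u_a(m)$ whenever $Tu=0$.

Call $s,s'$ adjacent if $\Omega(f_s,f_{s'})\ne0$. The solution of $Tu=0$ with $U(m')=f_b$ vanishes for $|m-m'|<R$, and has $u(m'+R)=-T_R^{-1}e_b$. Hence the kernel $-1_{m>m'}\Omega(f_{(m,a)},f_{(m',b)})$ is the inverse of $T$ on sequences that vanish near $-\infty$. The indicator of a connected component for our adjacency commutes with this kernel, and thus with $T$. So there is only one component.

Finally,
\[
\tfrac12[h\cdot h,f\cdot g]=\Omega(h,f)\,h\cdot g+\Omega(h,g)\,f\cdot h .
\]
Taking $f=g$ shows that $f_s\cdot f_{s'}\in\mathfrak y$ for adjacent sites. Induction along a path then gives this for all $s,s'$. Thus $\mathfrak y=\mathfrak{sp}(2d,\C)$.
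\end{proof}

\subsection{One almost period}\label{period}
From now on
\[
q=q_n,\qquad q'=q_{n+1},\qquad \Delta=q\alpha-p_n,\qquad h=\lfloor q/2\rfloor .
\]
Recall that $\frac1{2q'}<|\Delta|<\frac1{q'}$, and that any $q$ consecutive points of an orbit are $\frac1{2q}$-separated. We fix a \emph{resonant subsequence} of $n$, along which $(\ln q')/q\to\beta$.

Let $M(\zeta)$ be $A_{[-h,q-h)}$ at the phase $\theta+\zeta$, so that $M_n=M(0)$. Write
\[
\chi(z,\zeta)=z^{-d}\det(z-M(\zeta))=\sum_{|j|\le d}b_j(\zeta)z^j,\qquad D(\zeta)=\chi(1,\zeta).
\]
Then $b_j=b_{-j}=\pm\tr\Lambda^{d-j}M$. We omit $\zeta$ when it is $0$.

Fix a row $a$. A dot denotes the derivative with respect to the value of the potential at the site $(0,a)$, and a prime on a function the derivative in $\zeta$. By Lemma \ref{upper},
\begin{equation}\label{bj}
|b_j(\zeta)|\le e^{(L-|j|\gamma+o(1))q}.
\end{equation}
By the product rule, the same bound holds for the Lipschitz constant of $b_j$ if $v$ is Lipschitz. If $v\in C^2$, it holds for $b_j'$, $b_j''$, $\dot b_j$ and $\dot b_j'$.

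Extend the potential $q$-periodically from $[-h,q-h)$, and let $H_n^\pm$ be the resulting operator on the $wq$-dimensional space of sequences with $u(\cdot+q)=\pm u$. Adding $-\chi(\pm1)/\dot\chi(\pm1)$ to the potential at $(0,a)$ makes $\chi(\pm1)$ vanish, and so makes $E$ an eigenvalue. By self-adjointness,
\begin{equation}\label{ring}
\dist(E,\sigma(H_n^\pm))\le|\chi(\pm1)/\dot\chi(\pm1)|.
\end{equation}

\subsection{Local dimensions}\label{dims}
We use the following standard facts, see \cite{fa}.
\begin{itemize}
\item One has $\overline d_\mu\le1$ almost everywhere.
\item Almost everywhere on a closed set $S$, $\underline d_\mu$ is at most the Hausdorff dimension of $S$, and $\overline d_\mu$ is at most its upper box dimension.
\item If $\mu\ll\tilde\mu$, then the local dimensions of $\mu$ and $\tilde\mu$ agree $\mu$-almost everywhere.
\end{itemize}
Every $\mu_\varphi$ is absolutely continuous with respect to $\sum_{m,a}2^{-|m|}\mu_{\delta_{(m,a)}}$, and a shift of $m$ only replaces $\theta$ by $\theta+m\alpha$. It therefore suffices to prove the statements about spectral measures for
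\[
\mu=\mu_{\delta_{(0,a)}}.
\]
Likewise, it suffices to consider eigenvalues that are atoms of $\mu$.

\section{A scalar recurrence and proof of Theorem \ref{T3}}

\begin{lemma}\label{rec}
Let $v$ be Lipschitz, let $u$ be any sequence, and put $g=(H-E)u$. Then, uniformly in $u$, in $\ell\in\Z$ and in $|i|\le d$,
\begin{multline*}
\Big\|\sum_{|j|\le d}b_j(\ell\Delta)\,U((\ell+i+j)q)\Big\|\\
\le e^{(L+o(1))q}\sum_{|m-\ell q|\le2dq}e^{-\gamma|m-(\ell+i)q|}\big(\|g(m)\|+|\Delta|\,1_{|m-\ell q|\ge h}\|U(m)\|\big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\tilde x_m$ be the $q$-periodic sequence equal to $x_m$ on $\ell q+[-h,q-h)$. For $|m-\ell q|\le2dq$ we have $U(m+1)=A(\tilde x_m)U(m)+F(m)$, where
\[
\|F(m)\|\le C\big(\|g(m)\|+|\Delta|\,1_{|m-\ell q|\ge h}\|U(m)\|\big).
\]
For $0\le p<q$, let $B_p'$ and $B_p$ be the transfer matrices of $\tilde x$ across $[0,p]$ and $[p+1,q)$. Their product $\tilde M=B_pB_p'$ is conjugate to $M(\ell\Delta)$, and
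\begin{equation}\label{duh}
U((j+1)q)-\tilde MU(jq)=\sum_{p=0}^{q-1}B_pF(jq+p).
\end{equation}

Write $\adj(z-\tilde M)B_p=\sum_{k=1}^{2d}Z_{p,k}z^{2d-k}$. Regard $z$ as the shift in $j$, apply $\adj(z-\tilde M)$ to \eqref{duh}, and evaluate at $j=\ell+i-d$. This gives
\[
\sum_{|j|\le d}b_j(\ell\Delta)U((\ell+i+j)q)=\sum_{p,k}Z_{p,k}F\big((\ell+i+d-k)q+p\big).
\]

For any matrix $Y$,
\[
\tr\big(\adj(z-\tilde M)B_pY\big)=-\partial_\tau\det\big(z-B_p(B_p'+\tau Y)\big)\big|_{\tau=0}.
\]
Hence $\tr(Z_{p,k}Y)=\pm\tr\big(\Lambda^kB_p\,\partial_\tau\Lambda^k(B_p'+\tau Y)|_{\tau=0}\big)$. The derivative of a $k\times k$ minor is a combination of minors of size $k-1$. So, by Lemma \ref{upper},
\[
\|Z_{p,k}\|\le C|B_p|_k|B_p'|_{k-1}\le e^{(L+o(1))q}e^{-\gamma(|d-k|(q-p)+|d-k+1|p)}.
\]
It remains to note that $|d-k|(q-p)+|d-k+1|p=|(d-k)q+p|$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
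Let $u$ be an eigenfunction with $\|U(0)\|=1$, and let $j_0$ maximize $|b_j|$. Apply Lemma \ref{rec} with $\ell=0$ and $i=-j_0$. Since $U(m)\to0$, the left side is at least $|b_{j_0}|/2$ for large $n$. The right side is at most $|\Delta|e^{(L+o(1))q}$. This proves the inequality. Taking $k=0$ in it, along the resonant subsequence, gives $L\ge\beta$.
\end{proof}

\section{Estimates at a fixed energy}

From now on $v$ is given by \eqref{v}, and $E$ lies in a fixed compact interval containing all the spectra.

Given $y\in\T$ and $0<\delta\le1$, let $j$ be the least integer with $2^{-j}\le\delta/4$, and let $k$ be an integer nearest to $2^jy$, taken modulo $2^j$. We call $\xi^{b,0}_{j,k}$ and $\xi^{b,1}_{j,k}$ the \emph{value} and \emph{slope} coefficients of row $b$ attached to $y$ at scale $\delta$. They affect $v$ only within distance $5\delta/8$ of $y$. Near $y$, they add to $v_b$ a constant and an affine function, respectively.

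Suppose we fix all coefficients except the value coefficients attached at scale $\delta$ to a $\delta$-separated set. Then the components of $v$ at the points of this set are independent, and uniform on intervals of length comparable to $\delta^\nu$.

\subsection{General position}
For $G\in\Sp(2d,\R)$, the function $\chi_t(z)=z^{-d}\det(z-(I+tJ_a)G)$ is affine in $t$. So the resultant
\[
\mathcal R(G)=\chi_t(1)\,\partial_t\chi_t(-1)-\chi_t(-1)\,\partial_t\chi_t(1)
\]
is a polynomial in $G$ that does not depend on $t$.

\begin{lemma}\label{gp}
Let $\Pi=\Pi(z)$ and $\Pi'=\Pi(z')$, where $z,z'$ are independent and uniform on cubes of side $\sigma\le1$ in a fixed bounded subset of $\R^{Kw}$. Let $G_0$ lie in a fixed compact subset of $\Sp(2d,\R)$. There are $C,c>0$ such that for all $B,B'\in\Sp(2d,\R)$, $k\le d$ and $\tau>0$,
\begin{align}
\PP\big(|B\Pi B'|_k<\tau|B|_k|B'|_k\big)&\le C\sigma^{-C}\tau^c,\label{gp1}\\
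\PP\big(|\mathcal R(\Pi B\Pi'G_0)|<\tau|B|_d|B|_{d-1}\big)&\le C\sigma^{-C}\tau^c.\label{gp2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal K\subset\Sp(2d,\R)$ be compact, and let $Q$ be a cube containing the given bounded set. Consider vector-valued polynomial functions $F$ of bounded degree on $\Sp\times\Sp$. They form a finite-dimensional space, on which $\sup_{Q^2}\|F(\Pi(z),\Pi(z'))\|$ is a norm by Lemma \ref{zar}. This norm is therefore at least $c\sup_{\mathcal K^2}\|F\|$.

By the Remez inequality in several variables \cite{bg}, a polynomial of bounded degree is less than $\tau$ times its supremum over a fixed cube only on a subset of measure at most $C\tau^c$. Dividing by the volume of the small cubes, we get
\[
\PP\big(\|F(\Pi,\Pi')\|<\tau\sup\nolimits_{\mathcal K^2}\|F\|\big)\le C\sigma^{-C}\tau^c .
\]

By \eqref{KAK}, $|BOB'|_k=|B|_k|B'|_k$ for some orthogonal symplectic $O$. This proves \eqref{gp1}.

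For \eqref{gp2} we may assume, after a fixed symplectic conjugation, that $f_a$ is the first basis vector of the $d$-th symplectic plane. By \eqref{KAK}, multiplication on both sides by elements of a fixed compact set turns $B$ into
\[
G=\bigoplus_{j<d}\begin{pmatrix}3s_j&0\\0&(3s_j)^{-1}\end{pmatrix}\oplus\begin{pmatrix}0&-s_d^{-1}\\ s_d&0\end{pmatrix}.
\]
For this matrix, $\chi_t(z)=P(z)(z+z^{-1}\pm s_dt)$, where
\[
P(z)=\prod_{j<d}\big(z+z^{-1}-3s_j-(3s_j)^{-1}\big).
\]
Thus $|\mathcal R(G)|=4s_d|P(1)P(-1)|\ge4s_d\prod_{j<d}s_j^2=4|B|_d|B|_{d-1}$, which proves \eqref{gp2}.
\end{proof}

\subsection{Large deviations}
Let $I\subset\Z$ be an interval with $|I|\le q$. Let $\EE_I$ denote averaging over the value coefficients attached at scale $\frac1{2q}$ to the phases $\theta+m\alpha$, $m\in I$. For $k\le d$ put $X_I^k=\ln|A_I|_k$.

We need an elementary inequality. Let $p(t)=p_0+tp_1$ be vector-valued, and let $t_0$ minimize $\|p\|$ on $[-1,1]$. Then $\|p_1\|\,|t-t_0|\le2\|p(t)\|$ on $[-1,1]$, so
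\begin{equation}\label{aff}
\|p_1\|\le\max_{[-1,1]}\|p\|\le\frac{6\|p(t)\|}{|t-t_0|},\qquad t\in[-1,1].
\end{equation}

\begin{lemma}\label{conc}
For $0<\eps<1$, $\ \PP(X_I^k<\EE_IX_I^k-\eps q)\le e^{-c\eps^2q}$.
\end{lemma}

\begin{proof}
Let $\EE_i$ denote averaging over one of the $w|I|$ coefficients involved. By \eqref{aff}, $\EE_i\exp(\frac12|X_I^k-\EE_iX_I^k|)\le C$. Reveal the coefficients one at a time. By Jensen's inequality, the martingale differences $Y_i$ satisfy the same bound conditionally on the past. Hence $\EE(e^{-\lambda Y_i}\mid\text{past})\le e^{C\lambda^2}$ for $0\le\lambda\le1/4$. Chebyshev's inequality, with $\lambda$ a small multiple of $\eps$, finishes the proof.
\end{proof}

The next lemma is a form of stochastic stability of Lyapunov exponents, cf. \cite{ly}. It has no exceptional potentials, energies or phases.

\begin{lemma}\label{mean}
For every $\xi$ and $E$, $\ \EE_IX_I^k\ge L^k|I|-o(q)$, uniformly in intervals $I$ with $|I|\le q$.
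\end{lemma}

\begin{proof}
Fix $0<\eps<1/2$. Since $X_I^k\ge0$, we may assume that $N=|I|\ge\eps q$. Let $y$ be the phase of the left endpoint of $I$, and let $X(y')$ denote $\ln|A_{[0,N)}|_k$ at the phase $y'$.

The $\frac1{4q}$-neighborhood of $\{y+m\alpha:0\le m\le\eps q\}$ has measure at least $\eps/2$. By the subadditive ergodic theorem, for large $n$ it contains a point where $X\ge(L^k-\eps)N$. A shift by $m\alpha$ changes $X$ by at most $Cm$. So there is $y'$ with $\dist(y,y')\le1/q$ and $X(y')\ge L^kN-C\eps q$.

Let $\mathbf x'\in\R^{wN}$ list the values of $v-E$ along the orbit of $y'$, for the given $\xi$. Let $\mathbf x$ be the corresponding list for $y$, with the coefficients averaged by $\EE_I$ chosen at random. Then $|\mathbf x-\mathbf x'|_\infty\le C/q$. Writing $\mathbf A(\mathbf x)$ for the associated product of transfer matrices, put
\[
f(z)=\EE_I\ln|\mathbf A(\mathbf x+z(\mathbf x'-\mathbf x))|_k,\qquad z\in\C.
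\]
This function is subharmonic, $f(0)=\EE_IX_I^k$, and $f(1)=X(y')$. By Lemma \ref{upper}, $f\le L^kN+\eps q$ on $|z|\le q^{1/2}$ for large $n$.

If $|z|\le q^{-\nu-2}$, passing from $0$ to $z$ amounts to moving each coefficient by a complex number of size at most $\kappa=Cq^{-3}$. Move them one at a time. By \eqref{aff}, each move increases the average by at most
\[
\frac12\int_{-1}^1\ln\Big(1+\frac{6\kappa}{|t-t_0|}\Big)dt\le C\sqrt\kappa .
\]
So $f(z)\le f(0)+1$ on this small disc. The three circles theorem now gives
\[
L^kN-C\eps q\le f(1)\le\frac{f(0)+1}{2\nu+5}+\frac{2\nu+4}{2\nu+5}\,(L^kN+\eps q).
\]
Hence $f(0)\ge L^kN-C'\eps q$, with $C'$ independent of $\eps$.
\end{proof}

\section{Estimates at spectrally typical energies}

Let $\QQ(d\xi,dE)=\PP(d\xi)\,\mu(dE)$, where $\mu$ depends on $\xi$. Let $\xi_*(\delta)$ be the value coefficient of row $a$ attached to $\theta$ at scale $\delta$.

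\begin{lemma}\label{avg}
If a Borel set $\mathcal B$ of pairs $(\xi,E)$ does not depend on $\xi_*(\delta)$, then
\[
\QQ(\mathcal B)\le C\delta^{-\nu}\sup_E\PP\{\xi:(\xi,E)\in\mathcal B\}.
\]
\end{lemma}

\begin{proof}
Fix the other coefficients. Then $H=H_0+t\Psi$, where $t$ is uniform on an interval of length comparable to $\delta^\nu$, and $\Psi$ is bounded and dominates the projection onto $\delta_{(0,a)}$. Spectral averaging \cite[Section 4]{ch} states that in this situation $\int\mu_t(B)\,dt\le C|B|$ for every Borel set $B\subset\R$. Apply this to the section of $\mathcal B$, and integrate over the other coefficients.
\end{proof}

Define
\[
\mathcal R_n=\chi(1)\dot\chi(-1)-\chi(-1)\dot\chi(1),\qquad
\mathcal S_n=D'(0)\dot D(0)-D(0)\dot D'(0).
\]

\begin{prop}\label{typ}
For $\QQ$-almost every $(\xi,E)$, the following hold as $n\to\infty$.
\begin{itemize}
\item[(P1)] $\ln|A_I|_k\ge L^k|I|-o(q)$ for $k\le d$, uniformly in intervals $I\subset(0,q)$ and $I\subset(-q,0)$.
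\item[(P2)] $|\mathcal R_n|\ge e^{(2L-\gamma-o(1))q}$.
\item[(P3)] $|\mathcal S_n|\ge e^{-o(q)}\dot D(0)^2$.
\item[(P4)] Suppose that $\gamma>0$ and $\beta<\infty$. For every $\eps>0$ there is $\eta>0$ such that, for large $n$ and $\max\{q,e^{-\eta q}q'\}\le N\le q'$, both $|A_{[1,N)}|_d$ and $|A_{[-N+1,0)}|_d$ are at least $e^{(L-\eps)N}$.
\end{itemize}
\end{prop}

\begin{proof}
The Lyapunov exponents depend on all coefficients, so we apply Lemma \ref{avg} only to events that do not mention them. In each step, $\eps$ runs through a sequence tending to $0$.

\smallskip
\emph{Proof of (P1).} The phases of these intervals are at distance at least $\frac1{2q}$ from $\theta$. So the event in Lemma \ref{conc} does not depend on $\xi_*(\frac1{2q})$, and its $\QQ$-measure is at most $Cq^\nu e^{-c\eps^2q}$. There are at most $2q^2$ intervals. The Borel--Cantelli lemma and Lemma \ref{mean} give (P1).

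\smallskip
\emph{Proof of (P2).} Let $t$ be the $a$-th component of $x_0$. By \eqref{transv}, $A(x_0)=G_0(I+tJ_a)$, where $G_0$ does not depend on $t$. A cyclic permutation of the factors of $M(0)$ shows that
\[
\mathcal R_n=\mathcal R\big(A_{[-K,0)}\,B\,A_{[1,K+1)}\,G_0\big),
\]
where
\[
B=A_{[-h,-K)}\;A_{[q-h-K,q-h)}\;A_{[K+1,q-h-K)} .
\]
Apply Lemma \ref{gp} to the three factors of length $K$, with $\sigma$ comparable to $q^{-\nu}$ and $\tau=e^{-\eps q}$. Outside an event of probability at most $Cq^Ce^{-c\eps q}$, we have for all $k\le d$
\[
|\mathcal R_n|\ge\tau|B|_d|B|_{d-1},\qquad |B|_k\ge\tau|A_{[-h,-K)}|_k|A_{[K+1,q-h-K)}|_k .
\]
This event does not depend on $\xi_*(\frac1{2q})$. By Lemma \ref{avg} and Borel--Cantelli, $\QQ$-almost surely these inequalities hold for all large $n$. Together with (P1) they give (P2).

\smallskip
\emph{Proof of (P3).} Write $D(\zeta)=D_0(\zeta)+v_a(\theta+\zeta)\dot D(\zeta)$, where $D_0$ and $\dot D$ involve only the other sites. At $\zeta=0$,
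\[
\mathcal S_n=D_0'\dot D-D_0\dot D'+v_a'(\theta)\dot D^2 .
\]
Neither $\mathcal S_n$ nor $\dot D(0)$ depends on $\xi_*(\frac1{2q})$. The corresponding slope coefficient enters them only through $v_a'(\theta)$. Averaging over it gives $\PP(|\mathcal S_n|<\tau\dot D(0)^2)\le Cq^\nu\tau$. Take $\tau=e^{-\eps q}$ and conclude as before.

\smallskip
\emph{Proof of (P4).} The two sides are treated in the same way, so we consider the right one. The phases of $[0,q')$ are $\frac1{2q'}$-separated. Apply \eqref{gp1} and Lemma \ref{avg} at this scale, with $\tau$ a large negative power of $q'$. By Borel--Cantelli, almost surely, for large $n$,
\begin{equation}\label{glue}
|A_{[m_1,m_3)}|_d\ge(q')^{-C}|A_{[m_1,m_2)}|_d|A_{[m_2,m_3)}|_d
\end{equation}
for all $1\le m_1\le m_2\le m_3\le q'$. Here $\Pi$ is $A_{[m_2,m_2+K)}$, and the case $m_3-m_2<K$ is trivial.

Call $m\in[1,q')$ \emph{bad} if $X_I^d<\EE_IX_I^d-\eps q$ for some interval $I\subset[1,q')$ with left endpoint $m$ and $|I|\le q$. With $c$ from Lemma \ref{conc}, put $\eta=c\eps^2/(2\nu+2)$ and $\delta=e^{-2\eta q}$.

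At most $4q'\delta$ sites of $[1,q')$ have phase within $\delta$ of $\theta$. If $[m,m+q)$ contains none of them, Lemmas \ref{conc} and \ref{avg} give
\[
\QQ(m\text{ is bad})\le Cq\,\delta^{-\nu}e^{-c\eps^2q}=Cq\delta .
\]
So the expected number of bad sites is at most $Cqq'\delta$. By Markov's inequality and Borel--Cantelli, for large $n$ their number is at most $q'e^{-3\eta q/2}\le Ne^{-\eta q/2}$.

Now let $\eps<\gamma/100$. Partition $[1,N)$ into blocks $I_i$ with lengths between $q/5$ and $q/2$. Call a block good if its left endpoint is not bad, and put $G_i=\Lambda^dA_{I_i}$. By Lemmas \ref{upper} and \ref{mean}, along a run of good blocks,
\[
\|G_i\|\ge e^{L|I_i|-2\eps q},\qquad\|G_{i+1}G_i\|\ge\omega\|G_{i+1}\|\|G_i\|,\qquad\omega=e^{-4\eps q}.
\]
The ratio of the second singular value of $G_i$ to the first is
\[
\big(|A_{I_i}|_{d-1}/|A_{I_i}|_d\big)^2\le\kappa:=e^{-2\gamma q/5+6\eps q}=o(\omega^2).
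\]

We argue as in the avalanche principle \cite{gs}. Write $G_i/\|G_i\|=\langle e_i,\cdot\rangle e_i'+O(\kappa)$, where $e_i,e_i'$ are the top singular vectors. Then $|\langle e_{i+1},e_i'\rangle|\ge\omega-3\kappa$. Suppose that a unit vector $y$ has $|\langle e_i,y\rangle|\ge\omega/2$. Then $\|G_iy\|\ge\omega\|G_i\|/2$, and the direction of $G_iy$ is within $C\kappa/\omega$ of $\pm e_i'$. So this direction has the same property with $i+1$ in place of $i$. It follows that $\ln|A_I|_d\ge(L-35\eps)|I|$ for each maximal run $I$ of good blocks.

Join the runs and the remaining blocks using \eqref{glue}. The number of junctions is at most twice the number of bad sites. Each junction costs $C\ln q'\le C'q$ in the logarithm, since $\beta<\infty$, and each remaining block costs at most $Lq$. The total cost is $O(qNe^{-\eta q/2})=o(N)$. This proves (P4) with $36\eps$ in place of $\eps$.
\end{proof}

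A \emph{generalized eigenfunction} is a real solution of $Hu=Eu$ with $\|U(0)\|=1$ and $\|U(m)\|\le C(1+|m|)$. By Schnol's theorem, one exists for $\mu$-almost every $E$. We call $E$ \emph{typical} if it lies in the support of $\mu$, has a generalized eigenfunction, and satisfies (P1)--(P4). For almost every $\xi$, $\mu$-almost every $E$ is typical. We fix such a $\xi$ in the next three sections.

\section{Partial localization}

In this section $E$ is typical, $\gamma=\gamma(E)>0$, $u$ is any generalized eigenfunction, and $r_\ell=\|U(\ell q)\|$.

Call the cell $[\ell q,(\ell+1)q)$ \emph{regular} if $|A_{[\ell q,(\ell+1)q)}|_d\ge e^{(L-o(1))q}$. By (P1), the cells $\ell=0,-1$ are regular. Shifting the phase by $\ell\Delta$ changes $\Lambda^dA_{[0,q)}$ by at most $|\ell\Delta|e^{(L+o(1))q}$. So, for any fixed $\eta>0$, all cells with $|\ell\Delta|\le e^{-\eta q}$ are regular, uniformly in $\ell$.

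On a regular cell, Lemma \ref{three} gives
\begin{equation}\label{cell}
\|U(m)\|\le e^{o(q)}\big(e^{-\gamma(m-\ell q)}r_\ell+e^{-\gamma((\ell+1)q-m)}r_{\ell+1}\big).
\end{equation}
Suppose that the cells $\ell-1$ and $\ell$ are regular. Apply Lemma \ref{three} on $\ell q+[-h,q-h)$, and bound the boundary values by \eqref{cell}. We obtain
\begin{equation}\label{center}
|M(\ell\Delta)|_d\,r_\ell\le e^{(L-\gamma+o(1))q}\max\{r_{\ell-1},r_\ell,r_{\ell+1}\}.
\end{equation}

The next lemma contains the bound on the tunneling amplitude.

\begin{lemma}\label{size}
We have $\max_j|b_j|\le e^{(L-\gamma+o(1))q}$, and
\[
|b_1|=e^{(L-\gamma+o(1))q},\qquad|\dot\chi(\pm1)|=e^{(L+o(1))q},\qquad|D'(0)|=e^{(L+o(1))q}.
\]
In particular,
\begin{equation}\label{near}
\dist(E,\sigma(H_n^+))\le e^{-(\gamma-o(1))q}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{center} with $\ell=0$, because $|b_j|\le C|M(0)|_d$, $r_0=1$ and $r_{\pm1}\le Cq$.

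Let $P_0$ and $P_1$ be the sums of the $b_j$ over even and odd $j$, respectively. Then $\chi(\pm1)=P_0\pm P_1$ and $\mathcal R_n=2(P_1\dot P_0-P_0\dot P_1)$. By the first bound and \eqref{bj}, $|P_0\dot P_1|\le e^{(2L-2\gamma+o(1))q}$. So (P2) forces
\[
|P_1\dot P_0|\ge e^{(2L-\gamma-o(1))q}.
\]
Both factors must therefore attain their upper bounds from \eqref{bj}. Since $P_1-2b_1$ and $\dot P_1$ are exponentially smaller than these respective bounds, we get the claims on $b_1$ and $\dot\chi(\pm1)$.

Now (P3) gives $|\mathcal S_n|\ge e^{(2L-o(1))q}$, whereas $|D(0)\dot D'(0)|\le e^{(2L-\gamma+o(1))q}$. This yields the claim on $D'(0)$. Finally, \eqref{near} follows from \eqref{ring}.
\end{proof}

\begin{theorem}\label{PL}
Let $\beta<\infty$ and $0<\eps<\gamma/3$. For large $n$ and $q/2\le|m|<q'/2$:
\begin{itemize}
\item[(a)] if $|m|\ge q'e^{-(\gamma-2\eps)q}$, then $\|U(m)\|\le e^{-\eps|m|/5}$;
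\item[(b)] if $\eps<\gamma-\beta$, then $\|U(m)\|\le e^{-(\gamma-\beta-\eps)|m|}$.
\end{itemize}
\end{theorem}

\begin{proof}
We take $m>0$, the other case being the same. Let $\eta$ correspond to $\eps/4$ in (P4).

\smallskip
\emph{Case 1: $2m\ge e^{-\eta q}q'$.} By (P4) and Lemma \ref{three} on $[1,2m)$, we have $\|U(m)\|\le e^{-(\gamma-\eps)m}$. This implies both claims.

\smallskip
\emph{Case 2: $2m<e^{-\eta q}q'$.} By Lemma \ref{size}, Taylor's formula and the bound on $D''$ from Section \ref{period},
\[
C|M(\zeta)|_d\ge|D(\zeta)|\ge|\zeta|e^{(L-o(1))q}\quad\text{for }e^{-(\gamma-\eps)q}\le|\zeta|\le e^{-\eta q}.
\]
Put
\[
\ell_0=\big\lceil e^{-(\gamma-\eps)q}/|\Delta|\big\rceil,\qquad\kappa=\max\{\eps,\gamma-\beta\}-\eps/2 .
\]
All indices used below lie in $[0,2m/q+3]$. They satisfy $|\ell\Delta|\le8m/(qq')\le e^{-\eta q}$, so their cells are regular.

For $\ell\ge\ell_0$, \eqref{center} bounds $r_\ell$ by $e^{-(\gamma-o(1))q}|\ell\Delta|^{-1}$ times the maximum on its right side. This factor is at most $e^{-\kappa q}<1$, so
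\[
r_\ell\le e^{-\kappa q}\max\{r_{\ell-1},r_{\ell+1}\}.
\]
Iterate this $\ell-\ell_0+1$ times, and then use the linear bound on $U$. We get
\begin{equation}\label{iter}
r_\ell\le Cm\,e^{-\kappa q(\ell-\ell_0+1)},\qquad \ell_0-1\le\ell\le m/q+1 .
\end{equation}

If $\ell_0=1$, then \eqref{iter}, \eqref{cell} and $\kappa\le\gamma$ give $\|U(m)\|\le e^{-\kappa m+o(m)}$, which implies both claims. Under the hypothesis of (b), we always have $\ell_0=1$ for large $n$.

If $\ell_0\ge2$, then $\ell_0\le4q'e^{-(\gamma-\eps)q}$, so the hypothesis of (a) gives $m\ge2\ell_0q$. Now \eqref{iter} and \eqref{cell} give $\|U(m)\|\le e^{-\kappa m/2+o(m)}$. Since $\kappa\ge\eps/2$, this proves (a).
\end{proof}

\section{Proof of Theorem \ref{T1}}

\emph{Case 2.} Let $E$ be an atom of $\mu$, so that it is typical. By (P2) and the upper bound on $\dot\chi(\pm1)$,
\[
\max_j|b_j|\ge e^{(L-\gamma-o(1))q}.
\]
This does not require $\gamma>0$. Theorem \ref{T3}, along the resonant subsequence, now gives $\gamma(E)\ge\beta$.

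By \eqref{near}, every typical $E$ with $\gamma(E)>0$ lies in one of the closed sets
\begin{equation}\label{zero}
\{E:\dist(E,\sigma(H_n^+))\le e^{-q_n/j}\text{ for all }n\ge j\},\qquad j\ge1 .
\end{equation}
Since $H_n^+$ has $wq_n$ eigenvalues, these sets have Hausdorff dimension zero. Thus $\mu$ is singular on $\{\gamma>0\}$, which completes Case 2.

\smallskip
\emph{Case 1.} Let $E$ be typical with $\gamma>\beta$. By Theorem \ref{PL}(b), every generalized eigenfunction decays at a rate at least $\gamma-\beta$. So $\mu$-almost every such $E$ is an eigenvalue, and $\mu$ is pure point on $\{\gamma>\beta\}$.

It remains to exclude faster decay. Suppose that $\|U(0)\|=1$ and $\|U(m)\|\le Ce^{-\kappa|m|}$ with $\kappa>0$. Apply Lemma \ref{rec} with $\ell=0$ and $i=1$. By Lemma \ref{size}, the term $b_{-1}U(0)$ dominates the left side. Hence
\[
e^{-\gamma q}\le e^{o(q)}|\Delta|\max_{|m|\ge h}e^{-\gamma|m-q|-\kappa|m|}
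\le e^{o(q)}|\Delta|\,e^{-q\min\{\kappa,(\gamma+\kappa)/2\}} .
\]
Along the resonant subsequence, this gives $\gamma\ge\beta+\min\{\kappa,(\gamma+\kappa)/2\}$. That is impossible if $\kappa>\gamma$. Otherwise it says that $\kappa\le\gamma-\beta$. \qed

\section{Proof of Theorem \ref{T2}}

The sets \eqref{zero} show that $\underline d_\mu=0$ almost everywhere on $\{\gamma>0\}$. We turn to $\overline d_\mu$.

\subsection{The upper bound}
We may assume that $\beta<\infty$. Fix rationals $g>0$ and $0<\eps<g/3$, an integer $n_0$, and put $g'=g-2\eps$. Let $S$ be the set of typical $E$ with $\gamma(E)\ge g$ for which, for all $n\ge n_0$,
\begin{itemize}
\item $\dist(E,\sigma(H_n^+))\le e^{-g'q}$;
\item Theorem \ref{PL}(a) holds for some generalized eigenfunction.
\end{itemize}
We estimate the number $N(\delta)$ of intervals of length $\delta$ needed to cover $S$.

Let $\delta$ be small and $m_0=\lceil10\eps^{-1}\ln(1/\delta)\rceil$. Choose $n$ with $q/2\le m_0<q'/2$. The first condition gives
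\[
N(\delta)\le Cq(1+e^{-g'q}/\delta).
\]
Next, put $m=\max\{m_0,\lceil q'e^{-g'q}\rceil\}<q'/2$. The second condition gives $\|U(\pm m)\|\le\delta^2$. So the restriction of $u$ to $[-m,m)$ is an approximate eigenvector, and $E$ is within $C\delta^2$ of one of the $2wm$ eigenvalues of the restriction of $H$ to this interval. Thus $N(\delta)\le Cm$.

Since $q\le2m_0$, the two bounds together give
\[
N(\delta)\le C_\eps\ln(1/\delta)\,(1+e^{-g'q}Y),\qquad Y=\min\{q',1/\delta\}.
\]
For large $n$ we have $Y\le e^{(\beta+\eps)q}$, so $e^{-g'q}Y\le Y^{1-g'/(\beta+\eps)}$. Since also $1\le Y\le1/\delta$, the closure of $S$ has upper box dimension at most $\max\{0,1-g'/(\beta+\eps)\}$.

Every typical $E$ with $\gamma(E)\ge g$ lies in $S$ for some $n_0$. Letting $\eps\to0$ and $g\uparrow\gamma(E)$ proves the upper bound.

\subsection{The lower bound}
Fix a rational $\eta>0$, and let $E$ be typical with $10\eta<\min\{\gamma,\beta-\gamma\}$. Let $n$ be large and in the resonant subsequence, so that
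\[
\omega:=|\Delta|e^{\gamma q}\le e^{-9\eta q}.
\]
Put $c_j(\ell)=b_j(\ell\Delta)/b_1$ and $\kappa=-b_0/(2b_1)$. By Lemma \ref{size} and \eqref{bj},
\begin{equation}\label{cj}
\begin{gathered}
c_0(0)=-2\kappa,\qquad c_{\pm1}(0)=1,\qquad|c_j(0)|\le e^{-9\eta q}\quad(|j|\ge2),\\
|c_j(\ell+1)-c_j(\ell)|\le e^{o(q)}\omega\quad\text{for all }j,\ell .
\end{gathered}
\end{equation}

For $\delta\ge|\Delta|$, let $u$ be the real vector $1_{[E-\delta,E+\delta]}(H)\delta_{(0,a)}$, normalized in $\ell^2$. Put $f_\ell=u_a(\ell q)$. Then
\[
f_0^2=\mu([E-\delta,E+\delta]),\qquad\sum_\ell f_\ell^2\le1,\qquad\|(H-E)u\|\le\delta .
\]
Lemma \ref{rec} with $i=0$ gives
\begin{equation}\label{eq}
\sum_{|j|\le d}c_j(\ell)f_{\ell+j}=e_\ell,\qquad\Big(\sum_\ell e_\ell^2\Big)^{1/2}\le\delta\,e^{(\gamma+o(1))q}.
\end{equation}

\smallskip
\emph{Step 1: the band edges carry little mass.} Suppose that $|\kappa\mp1|\le e^{-2\eta q}$ for one choice of sign, and take $\delta=e^{-(\gamma+\eta)q}$. By \eqref{cj} and \eqref{eq}, the second differences of $\tilde f_\ell=(\pm1)^\ell f_\ell$ are at most $e^{-(\eta-o(1))q}$ for $|\ell|\le e^{\eta q}$. So, in this range,
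\[
|\tilde f_\ell+\tilde f_{-\ell}-2f_0|\le\ell^2e^{-(\eta-o(1))q}.
\]
Average over $1\le\ell\le e^{\eta q/3}$ and use $\sum f_\ell^2\le1$. We get $|f_0|\le Ce^{-\eta q/6}$, and so $\mu([E-\delta,E+\delta])\le e^{-\eta q/4}$.

Moreover, $|\chi(\pm1)|\le Ce^{-2\eta q}|b_1|$. By \eqref{ring} and Lemma \ref{size}, $H_n^\pm$ has an eigenvalue within $\delta$ of $E$. Hence $E$ lies in the set $Z_n$ of points that can be joined to $\sigma(H_n^+)\cup\sigma(H_n^-)$ by a closed interval of $\mu$-measure at most $e^{-\eta q/4}$. Clearly $\mu(Z_n)\le4wq\,e^{-\eta q/4}$. By Borel--Cantelli, after discarding a $\mu$-null set of energies, we have
\begin{equation}\label{edge}
\big||\kappa|-1\big|>e^{-2\eta q}
\end{equation}
for all large $n$ in the resonant subsequence.

\smallskip
\emph{Step 2: spreading away from the edges.} Now take $\delta=|\Delta|$. We claim that
\begin{equation}\label{goal}
f_0^2\le e^{3\eta q}\omega .
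\end{equation}
We may assume that $f_0^2\ge\omega$. Let $m$ maximize $|f_\ell|\exp(-|\ell|e^{-3\eta q})$. Then
\[
|f_m|\ge|f_0|,\qquad|m|\le e^{3\eta q}\ln(1/\omega),\qquad|f_{m+j}|\le\exp(|j|e^{-3\eta q})\,|f_m| .
\]
By \eqref{cj}, it follows that $|c_j(m)-c_j(0)|\le e^{-3\eta q}$.

Suppose first that $|\kappa|>1+e^{-2\eta q}$. Then \eqref{eq} at $\ell=m$ gives
\[
2|\kappa||f_m|\le(2+Ce^{-3\eta q})|f_m|+e^{o(q)}\omega .
\]
So $f_0^2\le|f_m|\le e^{(2\eta+o(1))q}\omega$, which implies \eqref{goal}.

By \eqref{edge}, the remaining case is $|\kappa|<1-e^{-2\eta q}$. Define $Q_0(\ell)=f_\ell f_{\ell+1}$ and, for $j\ge1$,
\[
Q_j(\ell)=\sum_{i=\ell-j+1}^{\ell+1}f_if_{i+j-1}-\sum_{i=\ell-j+1}^{\ell-1}f_if_{i+j+1}.
\]
These forms satisfy
\begin{align*}
Q_0(\ell)-Q_0(\ell-1)&=f_\ell\,(f_{\ell+1}-f_{\ell-1}),\\
Q_j(\ell)-Q_j(\ell-1)&=(f_{\ell+j}+f_{\ell-j})(f_{\ell+1}-f_{\ell-1}).
\end{align*}
Let $\mathcal E(\ell)=\sum_{j=0}^dc_j(\ell)Q_j(\ell)$. Since $c_j=c_{-j}$,
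\[
\mathcal E(\ell)-\mathcal E(\ell-1)=e_\ell(f_{\ell+1}-f_{\ell-1})+\sum_{j=0}^d\big(c_j(\ell)-c_j(\ell-1)\big)Q_j(\ell-1).
\]
By \eqref{cj}, \eqref{eq} and the Cauchy--Schwarz inequality, the absolute values of these increments have sum at most $e^{o(q)}\omega$. The $c_j$ are bounded in $\ell$, so $\mathcal E(\ell)\to0$ at infinity. Therefore $|\mathcal E(m)|\le e^{o(q)}\omega$. On the other hand,
\[
\mathcal E(m)=f_m^2+f_{m+1}^2-2\kappa f_mf_{m+1}+O(e^{-3\eta q})f_m^2\ge\tfrac12e^{-2\eta q}f_m^2 .
\]
This proves \eqref{goal}.

\smallskip
We have shown that
\[
\mu([E-|\Delta|,E+|\Delta|])\le|\Delta|\,e^{(\gamma+3\eta)q}
\]
along the resonant subsequence. Hence $\overline d_\mu(E)\ge1-(\gamma+3\eta)/\beta$, also when $\beta=\infty$. Letting $\eta\to0$ completes the proof. \qed

\section{Proof of Proposition \ref{large}}

Averaging over one value coefficient gives
\[
\EE\ln|v_a(y)-v_b(y')|\ge\nu\ln\dist(y,y')-C.
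\]
So, almost surely,
\[
\mathcal I=\frac1{w^2}\sum_{a,b}\iint\ln|v_a(y)-v_b(y')|\,dy\,dy'>-\infty .
\]

Let $H_N(\theta)$ be the restriction to $[0,N)$ of the operator with potential $\lambda v$. The function $\det(H_N(\theta)\otimes I-I\otimes H_N(\theta'))$ is a polynomial in $\lambda$ of degree $(wN)^2$, with leading coefficient
\[
\prod_{a,b}\prod_{0\le i,j<N}\big(v_a(\theta+i\alpha)-v_b(\theta'+j\alpha)\big).
\]
For any $z\in\C$, the mean of $\ln|\lambda-z|$ over $[\lambda_0,2\lambda_0]$ is at least $\ln\lambda_0-2$. So the mean of $(wN)^{-2}\ln|\det|$ over $\lambda,\theta,\theta'$ is at least $\ln\lambda_0-2+\mathcal I$.

The determinant is also the product of all differences between the eigenvalues of $H_N(\theta)$ and those of $H_N(\theta')$. The eigenvalue distributions converge weakly to $\mathcal N_\lambda$, and $\ln|E-E'|$ is upper semicontinuous. By Fatou's lemma,
\[
\frac1{\lambda_0}\int_{\lambda_0}^{2\lambda_0}\!\!\iint\ln|E-E'|\,d\mathcal N_\lambda(E)\,d\mathcal N_\lambda(E')\,d\lambda\ge\ln\lambda_0-2+\mathcal I .
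\]

The Thouless formula for block Jacobi matrices \cite{cs} reads
\[
L(E)=w\int\ln|E-E'|\,d\mathcal N_\lambda(E')-\ln|\det T_1| .
\]
So the mean of $L$ over $E$ and $\lambda$ is at least $w\ln\lambda_0-C$. On the spectrum, each $L_j$ is at most $\ln\lambda+C$. Thus $\ln\lambda+C-\gamma_\lambda$ is nonnegative and has bounded mean, which is the claim. \qed

\begin{thebibliography}{99}

\bibitem{ajs} A. Avila, S. Jitomirskaya and C. Sadel, Complex one-frequency cocycles, J. Eur. Math. Soc. 16 (2014).

\bibitem{ayz} A. Avila, J. You and Q. Zhou, Sharp phase transitions for the almost Mathieu operator, Duke Math. J. 166 (2017).

\bibitem{bj} J. Bourgain and S. Jitomirskaya, Anderson localization for the band model, Lecture Notes in Math. 1745, Springer, 2000.

\bibitem{bg} Yu. Brudnyi and M. Ganzburg, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973).

\bibitem{cs} J. Chapman and G. Stolz, Localization for random block operators related to the XY spin chain, Ann. Henri Poincar\'e 16 (2015).

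\bibitem{chu} V. Chulaevsky, Anderson localization for generic deterministic operators, J. Funct. Anal. 262 (2012).

\bibitem{ch} J.-M. Combes and P. Hislop, Localization for some continuous, random Hamiltonians in $d$-dimensions, J. Funct. Anal. 124 (1994).

\bibitem{fa} K. Falconer, Techniques in Fractal Geometry, Wiley, 1997.

\bibitem{fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem{gj1} L. Ge and S. Jitomirskaya, Hidden subcriticality, symplectic structure, and universality of sharp arithmetic spectral results for type I operators, preprint, 2024.

\bibitem{gj2} L. Ge and S. Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies, arXiv:2612.25132.

\bibitem{gm} I. Goldsheid and G. Margulis, Lyapunov indices of a product of random matrices, Russian Math. Surveys 44 (1989).

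\bibitem{gs} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001).

\bibitem{go} A. Gordon, On the point spectrum of the one-dimensional Schr\"odinger operator, Uspekhi Mat. Nauk 31 (1976).

\bibitem{hs} R. Han and W. Schlag, Non-perturbative localization for quasi-periodic Jacobi block matrices, arXiv:2309.03423.

\bibitem{hsy} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{jk} S. Jitomirskaya and I. Kachkovskiy, Sharp arithmetic localization for quasiperiodic operators with monotone potentials, preprint, 2024.

\bibitem{jls} S. Jitomirskaya, N. Levi and T. Stoiber, (Sharp arithmetic) localization beyond transversality, arXiv:2610.17139.

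\bibitem{jl} S. Jitomirskaya and W. Liu, Universal hierarchical structure of quasiperiodic eigenfunctions, Ann. of Math. 187 (2018).

\bibitem{jlt} S. Jitomirskaya, W. Liu and S. Tcheremchantsev, Lower bounds on concentration through Borel transforms and quantitative singularity of spectral measures near the arithmetic transition, arXiv:2501.12153.

\bibitem{jz} S. Jitomirskaya and S. Zhang, Quantitative continuity of singular continuous spectral measures and arithmetic criteria for quasiperiodic Schr\"odinger operators, J. Eur. Math. Soc. 24 (2022).

\bibitem{kl} S. Klein, Anderson localization for one-frequency quasi-periodic block Jacobi operators, J. Funct. Anal. 273 (2017).

\bibitem{ly} F. Ledrappier and L.-S. Young, Stability of Lyapunov exponents, Ergodic Theory Dynam. Systems 11 (1991).

\bibitem{levi} N. Levi, Universality of packing dimension estimates for spectral measures of quasiperiodic operators: monotone potentials, arXiv:2502.03707.

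\bibitem{lwyz} X. Li, Z. Wang, J. You and Q. Zhou, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.

\bibitem{liu} W. Liu, A new proof of the sharp Gordon's lemma: no eigenvalues for Schr\"odinger operators with almost repetition potentials, arXiv:2501.03157.

\bibitem{wzz} Z. Wang, B. Zhang and Q. Zhou, The ultimate Ishii--Pastur theorem for whole-line ergodic block Jacobi operators, arXiv:2607.25808.

\end{thebibliography}

\end{document}
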